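\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\vol}{vol}
\newcommand{\ta}{\operatorname{tree-}\!\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mca}{\mathcal}
\newcounter{stm}
\newcommand{\sta}[2]{\par\medskip\refstepcounter{stm}\label{#1}\noindent(\thestm) \emph{#2}\par\medskip}

\title[Five obstructions to subpolynomial treewidth]{Five obstructions to subpolynomial treewidth:\\ a grid theorem for induced subgraphs of all graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Which induced subgraphs are forced by large treewidth? Any answer must include complete graphs, complete bipartite graphs, subdivided walls, line graphs of subdivided walls, and the arrays of Pohoata and Davies. Alecu, Chudnovsky, Hajebi and Spirkl proved that pinched graphs have no other obstruction. For general graphs this is false.

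We prove that the same five obstructions are the complete list for \emph{all} graphs once the treewidth is large compared to the number of vertices. For every $t$ and all large $n$, every $n$-vertex graph of treewidth at least $2^{(\log n)^{1-1/(14t)}}$ has one of the five, of order $t$, as an induced subgraph. This is best possible apart from the constant $14$. The theorem also holds for tree-independence number, with complete graphs removed from the list. A polynomial version characterizes the hereditary classes of subpolynomial tree-independence number.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Graphs are finite and simple, and logarithms are in base $2$ unless a base is shown. A graph $G$ \emph{contains} $H$ if some induced subgraph of $G$ is isomorphic to $H$; otherwise $G$ is \emph{$H$-free}. An \emph{induced minor} is obtained by deleting vertices and contracting edges. Paths are always induced, and we identify an induced subgraph with its vertex set. Two vertex sets are \emph{anticomplete} if they are disjoint and no edge joins them; otherwise they \emph{touch}. A vertex \emph{sees} a set if it has a neighbor in it.

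We write $\tw(G)$ for the treewidth of $G$, and $\alpha(X)$ for the size of a largest stable subset of $X\subseteq V(G)$. The \emph{tree-independence number} $\ta(G)$ is the least $k$ such that $G$ has a tree decomposition in which every bag $X$ satisfies $\alpha(X)\leq k$. It does not increase under taking induced minors \cite{DMS}.

For subgraphs, large treewidth has a single cause, the $t$-by-$t$ wall $W_{t\times t}$.

\begin{theorem}[Robertson and Seymour \cite{RS}]\label{thm:RS}
For every $t\in\N$, all graphs of large enough treewidth have a subgraph that is a subdivision of $W_{t\times t}$.
\end{theorem}

For induced subgraphs there are more. The \emph{$t$-basic obstructions} are $K_t$, $K_{t,t}$, the subdivisions of $W_{t\times t}$, and the line graphs of those subdivisions. A graph containing none of them is \emph{$t$-clean}.

A fifth family comes from a construction of Pohoata \cite{Pohoata} and Davies \cite{Davies}. Vertices $x_1,\ldots,x_t$ outside a path $L$ are \emph{aligned on $L$} if they all see $L$ and, in one of the two directions along $L$, every neighbor of $x_i$ comes strictly before every neighbor of $x_j$ whenever $i<j$. A \emph{$t$-array} consists of a stable set $\{x_1,\ldots,x_t\}$ and $t$ pairwise anticomplete paths, on each of which $x_1,\ldots,x_t$ are aligned. (These are the $(t,h)$-arrays of \cite{XII}, with $h$ arbitrary.) The Pohoata--Davies graphs are the arrays in which every $x_i$ has one neighbor in each path. A $t$-array is $4$-clean and has treewidth at least $t$ \cite{XII}.

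Our starting point is that, in one class of graphs, these five families tell the whole story. A graph is \emph{$c$-pinched} if it has no $c$ induced cycles through a common vertex that are otherwise pairwise anticomplete.

\begin{theorem}[Alecu, Chudnovsky, Hajebi, Spirkl \cite{XII}]\label{thm:pinched}
For all $c,t\in\N$, the $c$-pinched graphs containing neither a $t$-basic obstruction nor a $t$-array have bounded treewidth.
\end{theorem}

The hypothesis of being pinched cannot be dropped. Occultations \cite{Bonamy,IX} and layered wheels \cite{ST} have unbounded treewidth and avoid all five families. Adding them to the list does not help: for every graph $H$, there is a hereditary class of unbounded treewidth whose $H$-free members have bounded treewidth \cite{ABBT}.

There is, however, a difference in scale. Each of the five families has $n$-vertex members of treewidth $\Omega(\sqrt n)$, while the occultations and layered wheels just cited have treewidth $O(\log n)$. So one may ask which induced subgraphs are forced by treewidth $n^{\eps}$. The closest earlier result concerns induced minors.

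\begin{theorem}[Chudnovsky, Codsi, Fischer, Lokshtanov \cite{CCFL}]\label{thm:CCFL}
For every $t\in\N$ there are $c,\eps>0$ such that every $n$-vertex $K_t$-free graph with neither $K_{t,t}$ nor $W_{t\times t}$ as an induced minor has treewidth at most $2^{c(\log n)^{1-\eps}}$.
\end{theorem}

Chudnovsky, Codsi, E~S and Lokshtanov \cite{CCEL} removed the bound on the clique number, and obtained subpolynomial tree-independence number. These results do not identify the responsible induced subgraphs. A large complete bipartite induced minor does not force an array, as occultations show, and the induced subgraphs that it does force \cite{XVI} may have only logarithmic treewidth.

\subsection{Results}
We prove that the list from Theorem~\ref{thm:pinched} is the right one for all graphs.

\begin{theorem}\label{thm:main}
For every $t\in\N$ and all sufficiently large $n$, every graph on at most $n$ vertices with treewidth at least
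$$2^{(\log n)^{1-\frac{1}{14t}}}$$
contains a $t$-basic obstruction or a $t$-array.
\end{theorem}

In particular, treewidth $n^{\eps}$ forces one of the five obstructions, for any fixed $\eps>0$. None of the five families can be omitted. The shape of the bound is also the true one.

\begin{theorem}\label{thm:lower}
For every $t\geq 300$ and all sufficiently large $n$, there is a bipartite $t$-clean graph on at most $n$ vertices that contains no $t$-array and has treewidth at least $2^{(\log n)^{1-200/t}}$.
\end{theorem}

So the threshold for the five obstructions is $2^{(\log n)^{1-\Theta(1/t)}}$; we do not determine the implied constant. Theorem~\ref{thm:main} follows from a stronger statement in which cliques are allowed.

\begin{theorem}\label{thm:alpha}
For every $t\in\N$ and all sufficiently large $n$, every graph $G$ on at most $n$ vertices with $\ta(G)\geq 2^{(\log n)^{1-1/(13t)}}$ contains $K_{t,t}$, a subdivision of $W_{t\times t}$, the line graph of such a subdivision, or a $t$-array.
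\end{theorem}

A $t$-array has $K_{t,t}$ as an induced minor. Hence Theorem~\ref{thm:alpha} implies Theorem~\ref{thm:CCFL} and the subpolynomial bound of \cite{CCEL}, and our proof uses neither. By \cite{DFGKM,DMS}, it also gives an algorithm for \textsc{Maximum Weight Independent Set}, running in time $2^{n^{o(1)}}$, on graphs avoiding these four families. With only a grid excluded as an induced minor, that problem is NP-hard \cite{BC}.

Finally, we can find an obstruction of \emph{polynomial} order if we relax arrays. A \emph{$(d,r)$-swarm} in $G$ is a pair $(S,\mca L)$, where $S$ is a non-empty stable set, $\mca L$ is a set of at least $d|S|$ pairwise anticomplete paths in $G\setminus S$, and every path in $\mca L$ is seen by at least $r$ vertices of $S$.

\begin{theorem}\label{thm:poly}
For every $t\in\N$ there is $\gamma>0$ such that the following holds for every $\eps\in(0,1]$ and all sufficiently large $n$. Let $G$ be a $K_{t,t}$-free graph on at most $n$ vertices with $\ta(G)\geq n^{\eps}$, and let $s=\lfloor n^{\gamma\eps^2}\rfloor$. Then $G$ has the $s$-by-$s$ grid as an induced minor, or there is an $(s,s)$-swarm in $G$.
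\end{theorem}

Each outcome gives a bipartite induced minor of treewidth at least $s/2$, and so forces $\ta(G)\geq s/4$. Also $\ta(K_{t,t})=t$. Thus:

\begin{corollary}
A hereditary class has tree-independence number $n^{o(1)}$ if and only if it omits some $K_{t,t}$ and, among its members on at most $n$ vertices, the largest $s$ admitting an $s$-by-$s$ grid induced minor or an $(s,s)$-swarm is $n^{o(1)}$.
\end{corollary}

\subsection{Outline}
As in \cite{XII}, we first find an approximate obstruction and then refine it. Here the approximate obstruction is a swarm. To find one, we pass to an induced subgraph all of whose small subsets have much smaller treewidth, and we route a flow in it. If few vertices see much of the flow, we sample and shorten paths until the degrees are small, and Korhonen's theorem \cite{Korhonen} gives a grid. Otherwise we cut the paths into short pieces. By the choice of the subgraph, few pairs of pieces touch, and this gives a swarm. For the refinement, we show that a path seen by $r$ vertices must have length superpolynomial in $r$ if it is to carry no long alignment.

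The tools in Section~\ref{sec:flows} adapt known ideas. Region growing is due to Leighton and Rao \cite{LR}. Sampling from flows appears in \cite{GM} and, for induced minors, in \cite{KL}. Combining these with containers to pass from tree-independence number to treewidth is the method of Chudnovsky, E~S and Lokshtanov \cite{CEL}. We prove the versions that we need. Section~\ref{sec:zigzags} proves Theorem~\ref{thm:lower}, with graphs inspired by the zigzagged constellations of \cite{XVI} and the crooked chains of Bing \cite{Bing}. We refine a swarm in Section~\ref{sec:deal}, obtain one in Section~\ref{sec:obtain}, and combine the two steps in Section~\ref{sec:end}.

\section{Flows}\label{sec:flows}

In this section, $n$ is sufficiently large and $G$ has at most $n$ vertices. To treat both width parameters at once, let $\nu$ be either of the functions $X\mapsto|X|$ and $X\mapsto\alpha(X)$. It is monotone and subadditive, and it is additive on anticomplete sets. The \emph{$\nu$-width} of $G$ is the minimum over tree decompositions of the largest value of $\nu$ on a bag; this is $\tw(G)+1$ or $\ta(G)$.

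A \emph{weighting} is a probability distribution $w$ on $V(G)$. A set $X$ is \emph{$w$-balanced} if all components of $G\setminus X$ have weight at most $1/2$. The first lemma is standard.

\begin{lemma}\label{lem:sep}
Let $d\in\N$. If for every weighting $w$ there is a $w$-balanced set $X$ with $\nu(X)\leq d$, then $G$ has $\nu$-width at most $8d$.
\end{lemma}
\begin{proof}
We recurse on connected sets $C$ whose neighborhood $W$ has $\nu(W)\leq 4d+2$, starting with the components of $G$. Choose $I\subseteq W$ with $|I|=\nu(I)=\nu(W)$. Let $X$ be balanced for the uniform weighting of $I$, with $\nu(X)\leq d$; take $X=\varnothing$ if $W=\varnothing$. Pick $v\in C$ and create the bag $W\cup(X\cap C)\cup\{v\}$.

Every component $C'$ of $C\setminus(X\cup\{v\})$ lies in a component $D$ of $G\setminus X$. As $I\setminus(D\cup X)$ is anticomplete to $D$, we have $\nu(W\cap D)\leq|I\cap(D\cup X)|\leq 3d+1$. The neighborhood of $C'$ lies in $(W\cap D)\cup X\cup\{v\}$, so the recursion continues with $C'$. Every bag has $\nu$ at most $5d+3$.
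\end{proof}

A \emph{flow} for $w$ is a probability distribution on the oriented paths of $G$ (single vertices included) such that, for all $a,b$, the path starts at $a$ and ends at $b$ with probability at most $4w(a)w(b)$. When vertices are given lengths, the length of a path is the sum over all its vertices. A flow is \emph{geodesic} if, for some positive vertex lengths, each path in its support is a shortest path between its ends.

\begin{lemma}\label{lem:flow}
There is a constant $c_1$ such that if $G$ has $\nu$-width at least $k\geq16$, then for some weighting there is a geodesic flow whose random path $P$ satisfies
$$\mathbb E|P\cap F|\leq \frac{c_1\log^2n}{k}\,\nu(F)\quad\text{for all }F\subseteq V(G).$$
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:sep}, there is a weighting $w$ such that every $w$-balanced set has $\nu>k/16$. Some component of $G$ has weight more than $1/2$, so flows for $w$ exist. Let $p>0$ be the minimum over these flows of $\max_{F\neq\varnothing}\mathbb E|P\cap F|/\nu(F)$.

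By the minimax theorem, there is a probability distribution $(y_F)$ on the non-empty sets such that, for the lengths $x(v)=\sum_{F\ni v}y_F/\nu(F)$, every flow has expected length at least $p$. So the ordered pairs at $x$-distance less than $p$ have $(w\times w)$-measure less than $1/4$; otherwise, conditioning on them gives a shorter flow. Also $x(I)\leq1$ whenever $\nu(I)=|I|$.

Let $\ell(v)$ be the least power of two that is at least $\max\{x(v),1/n\}$. Then $\ell(I)\leq4$ whenever $\nu(I)=|I|$. Put $V_h=\{v:\ell(v)=h\}$ and $\vol(X)=\sum_h h\,\nu(X\cap V_h)$. Then $\vol(V(G))\leq4(\log n+1)$, and non-empty sets have volume at least $1/n$. Let $\lambda=p/(20\log n)$ and $X_0=\{v:\ell(v)>\lambda\}$, so $\nu(X_0)\leq4/\lambda$.

\sta{st:ball}{Every non-empty induced subgraph $G'$ of $G\setminus X_0$ has a non-empty set $B$ with $w(B)<1/2$ whose neighborhood $\partial$ in $G'$ satisfies $\nu(\partial)\leq4\vol(B)/\lambda$.}

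Fix $v\in G'$, and let $d(u)$ be the $\ell$-distance from $v$ to $u$ in $G'$. Let $B(\rho)=\{u:d(u)\leq\rho\}$, and let $\partial(\rho)$ be its neighborhood in $G'$. The volume can double at most $2\log n$ times, so there is $\rho_0\in[\lambda,(4\log n+1)\lambda]$ with $\vol(B(\rho_0+2\lambda))\leq2\vol(B(\rho_0))$.

Every $u\in\partial(\rho)\cap V_h$ has $\rho<d(u)\leq\rho+h$. Hence $\partial(\rho)\cap V_h$ and $\partial(\rho')\cap V_h$ are anticomplete when $\rho'\geq\rho+2h$. Grouping the values of $\rho$ by their residue modulo $2h$ gives
$$\int_{\rho_0}^{\rho_0+\lambda}\nu(\partial(\rho)\cap V_h)\,d\rho\leq2h\,\nu(B(\rho_0+2\lambda)\cap V_h).$$
Summing over $h$, we find $\rho\in[\rho_0,\rho_0+\lambda]$ with $\nu(\partial(\rho))\leq4\vol(B(\rho))/\lambda$. Any two vertices of $B(\rho)$ are at $x$-distance at most $2\rho<p$, so $w(B(\rho))^2<1/4$. This proves \eqref{st:ball}.
\medskip

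Starting from $G\setminus X_0$, apply \eqref{st:ball} repeatedly, deleting $B\cup\partial$ each time. The sets $B$ are pairwise anticomplete, so their volumes add up to at most $\vol(V(G))$. The union of $X_0$ and all the sets $\partial$ is $w$-balanced, and has $\nu=O(\log^2n/p)$. Thus $p=O(\log^2n/k)$.

Among the flows attaining $p$, choose one minimizing $\mathbb E|P|$. By linear programming duality, there are numbers $z_F\geq0$ such that it minimizes the expected length, among all flows for $w$, for the lengths $1+\sum_{F\ni v}z_F$. Therefore it is geodesic.
\end{proof}

Next we sample from a flow. We need a certificate of large treewidth that survives rerouting.

\begin{lemma}\label{lem:sample}
There is a constant $c_2$ such that the following holds for all large even $m$. Suppose that the random path of a flow in $G$ meets a set $Z$ with probability at most $1/100$, and meets each member of a non-empty family $\mca F$ of sets with probability at most $m^{-2}$. Let $C=c_2(1+\log|\mca F|/\log m)$. Then the support of the flow has paths $P_1,\ldots,P_q$, not necessarily distinct and all disjoint from $Z$, such that:
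\begin{enumerate}[\rm(a)]
\item each member of $\mca F$ meets at most $C$ of them; and
\item if $Q_1,\ldots,Q_q$ are connected sets, $Q_i$ contains the ends of $P_i$, and no vertex is in more than $C$ of the $Q_i$, then $\tw(G[\bigcup_iQ_i])+1\geq m/(1024C)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a suitable constant $D$ and all large even $m$, there is a $D$-regular graph $R$ on $\{1,\ldots,m\}$ whose second eigenvalue is at most $D/32$ \cite{Friedman}. In $R$, every set $A$ of at most $m/32$ vertices spans at most $D|A|/32$ edges.

Let $\mu$ be the flow and $w$ its weighting. Choose $a_1,\ldots,a_m$ independently from $w$. Then, independently for each edge $ij$ of $R$ with $i<j$, select at most one path from $a_i$ to $a_j$, taking $P$ with probability $\mu(P)/(4w(a_i)w(a_j))$. Overall, each edge receives $P$ with probability $\mu(P)/4$. Discard the paths that meet $Z$. The expected fraction of edges keeping a path is at least $0.99/4$. So with probability at least $0.14$, at least $Dm/16$ edges do.

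The edges of $R$ split into $D+1$ matchings, and the outcomes within a matching are independent. A given $F\in\mca F$ meets $j$ paths of a given matching with probability at most $m^{-j}$. For $c_2$ large, (a) therefore fails with probability at most $0.1$. Fix an outcome with (a) and with at least $Dm/16$ paths.

For (b), let $G'=G[\bigcup_iQ_i]$. There is a set $X$, the union of at most $32$ bags of an optimal tree decomposition of $G'$, such that every component of $G'\setminus X$ contains $a_i$ for at most $m/32$ indices $i$. By the choice of $R$, at most $Dm/32$ of the sets $Q_i$ avoid $X$. Thus $C|X|\geq Dm/32$, and (b) follows.
\end{proof}

As a first application, we get rid of large cliques.

\begin{lemma}\label{lem:cliques}
Let $t\in\N$ and let $n$ be large in terms of $t$. If $G$ is $K_{t,t}$-free and $\ta(G)\geq k\geq2^{\sqrt{\log n}}$, then $G$ has an induced subgraph with clique number at most $\log^3n$ and treewidth at least $k^{1/4}$.
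\end{lemma}
\begin{proof}
For a clique $Q_0$, possibly empty, let $U$ be its set of common neighbors. If $\alpha(U)<t$, let $F(Q_0)=Q_0\cup U$. Otherwise, let $F(Q_0)$ consist of $Q_0$ and those $v\in U$ that are complete to more than a $1-1/t$ fraction of the stable $t$-subsets of $U$. Any $t$ such vertices are complete to a common stable $t$-set. Since $G$ is $K_{t,t}$-free, $\alpha(F(Q_0))\leq t$ in both cases. Let $\mca F$ be the family of all $F(Q_0)$ with $|Q_0|\leq t^2\log n+1$.

Every clique $Q$ lies in a member of $\mca F$. Indeed, start with $Q_0=\varnothing$, and while $Q\not\subseteq F(Q_0)$, add a vertex of $Q\setminus F(Q_0)$ to $Q_0$. Each step multiplies the number of stable $t$-subsets of $U$ by at most $1-1/t$, and initially there are at most $n^t$.

Take the flow from Lemma~\ref{lem:flow} with $\nu=\alpha$. Apply Lemma~\ref{lem:sample} to $\mca F$, with $Z=\varnothing$ and $m=2\lceil k^{1/3}\rceil$. Here $C=O_t(\log^2n)$. Every clique meets at most $C$ of the paths, each in at most two vertices. So the union of the paths has clique number at most $2C$, and by (b) it has treewidth at least $k^{1/4}$.
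\end{proof}

\section{Zigzags}\label{sec:zigzags}

This section proves Theorem~\ref{thm:lower}, and nothing later depends on it.

A \emph{walk} is a map $f:\Z\to\Z$ with $|f(u+1)-f(u)|=1$ for all $u$. Let $B\geq b\geq1$ be integers. A walk $f$ is \emph{$(B,b)$-crooked} if, whenever $f(v)=f(u)+3\sigma B$ with $\sigma\in\{1,-1\}$, the following holds: as the argument moves from $u$ to $v$, the walk takes the value $f(u)+\sigma B$ and, then or later, the value $f(u)+\sigma b$. The \emph{zigzag} $z_{B,b}$ is the walk with $z_{B,b}(0)=0$ whose steps are periodic, with $B+b$ steps up from time $0$ followed by $B$ steps down.

\begin{lemma}\label{lem:crooked}
The walk $z_{B,b}$ is $(B,b)$-crooked. If $f$ is $(B,b)$-crooked, then so are $f\circ g$ for every walk $g$, and $z_{B',b'}\circ f$ for all $B'\geq 3B$ and $1\leq b'\leq B'$.
\end{lemma}
\begin{proof}
Let $z=z_{B,b}$. Since $z(B+b-u)=B+b-z(u)$, we may assume that $\sigma=1$. As $z$ never drops by more than $B$, we have $u<v$. We may assume that $u$ is the last time before $v$ at which $z$ takes the value $x=z(u)$. Then $z$ rises from $u$ to a peak of height at most $x+B+b<x+3B$, and falls by $B$ while staying above $x$. So the peak is above $x+B$, and the next valley is at most $x+b$.

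The claim about $f\circ g$ holds because $g$ makes its first visits to the integers between $g(u)$ and $g(v)$ in order.

Now let $z=z_{B',b'}$, and suppose that $z(f(v))=z(f(u))+3\sigma B$. Shrinking the interval between $u$ and $v$, we may assume that all interior values of $z\circ f$ lie strictly between the two end values. Then the same holds for $z$ on the interval between $f(u)$ and $f(v)$. If $z$ were not monotone there, it would have two consecutive turning points in the interior, with values at least $B'\geq3B$ apart, which is impossible. So $z$ is an isometry on that interval, and we apply the crookedness of $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $q=\lfloor(t-1)/108\rfloor$, so $q\geq t/200$. Put
$$h=\lceil(\log n)^{1-1/q}\rceil,\qquad M=3^h,\qquad C=3\lceil h^{1/q}\rceil.$$
For $1\leq i\leq h$, let $a_i$ be $C$ times the largest power of two dividing $i$. Let $B_i=3^i$ and $b_i=3^{\max\{0,i-a_i\}}$, and let
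$$F=z_{B_h,b_h}\circ\cdots\circ z_{B_1,b_1}.$$
By Lemma~\ref{lem:crooked}, $F$ is $(B_i,b_i)$-crooked for every $i$.

The zigzag $z_{B,b}$ is non-negative at non-negative times, and takes each value $x\geq0$ by time $3xB/b$. Hence the first time $T\geq0$ with $F(T)=M$ satisfies $T\leq M\prod_i3^{1+a_i}$. Since $\sum_ia_i\leq Ch(\log h+1)$, we have $\log T=O(h^{1+1/q}\log h)$, which is $o(\log n)$.

\sta{st:noalign}{Let $0\leq x_1<\cdots<x_t\leq M$ be integers. There is no interval of times, read in either direction, in which $F$ visits all of $x_1,\ldots,x_t$, and all visits to $x_j$ precede all visits to $x_k$ whenever $j<k$.}

Suppose there is one. For $a<j<k<t$, no $i$ satisfies
$$b_i\leq x_j-x_a,\qquad x_k-x_a\leq B_i,\qquad 3B_i\leq x_t-x_a.\eqno{(*)}$$
Otherwise, on its way from $x_a$ to $x_t$, the walk would visit $x_k$ and later $x_j$.

Fix $a<t$. Let $D=\log_3(x_t-x_a)$, and let $e_j=D-\log_3(x_j-x_a)\leq h$ for $j>a$. Suppose that $a<j<k$ and $e_k\geq3$. The interval $(D-e_k,D-1]$ contains a multiple $i$ of a power of two that is at least $e_k/3$. This $i$ lies in $\{1,\ldots,h\}$ and satisfies the last two conditions of $(*)$. So $b_i>x_j-x_a\geq1$, that is, $i-a_i>D-e_j$. Hence $e_j>a_i\geq h^{1/q}e_k$. It follows that at most $q$ indices $j>a$ have $e_j\geq3$. In other words, $[x_a,x_a+(x_t-x_a)/27]$ contains at most $q+1$ of the points.

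If $x_a$ is in the lower half of $[x_1,x_t]$, this interval has length at least $(x_t-x_1)/54$. So the lower half contains at most $27(q+1)$ points. Crookedness is invariant under reflection, so the same holds for the upper half. Thus $t\leq54(q+1)\leq108q$, a contradiction. This proves \eqref{st:noalign}.
\medskip

Let $G$ consist of a stable set of \emph{hubs} $0,\ldots,M$ and $M+1$ pairwise anticomplete copies of the path $0,1,\ldots,T$, where vertex $u$ of each copy is adjacent to the hub $F(u)$ only. Then $G$ is bipartite and has at most $n$ vertices. It has a $K_{M+1,M+1}$ minor, so $\tw(G)\geq3^h\geq2^{(\log n)^{1-200/t}}$.

Give the hub $y$ \emph{height} $y$, and give vertex $u$ of a copy height $F(u)$. Heights of adjacent vertices differ by at most one, and the vertices of height $y$ form the closed neighborhood $N[y]$. Vertices other than hubs have degree at most three.

\sta{st:noarray}{$G$ contains no $t$-array.}

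The stable set of a $t$-array would consist of hubs. Each path of the array passes through all intermediate heights, so these hubs are aligned in monotone order, say as $x_1<\cdots<x_t$. In one path of the array, take the subpath from the last neighbor of $x_1$ to the first neighbor of $x_t$. If it contained a hub $y$, then $x_1<y<x_t$, and the other paths of the array would meet $N[y]$. So the subpath lies in one copy, contrary to \eqref{st:noalign}. This proves \eqref{st:noarray}.
\medskip

Finally, $G$ has no triangle and no $K_{4,4}$. If $G$ contained a subdivision of $W_{t\times t}$, it would contain a graph $W$ obtained from $K_4$ by subdividing every edge at least twice. Each of the four branch vertices is a hub or has a hub as a neighbor in $W$, so $W$ contains three hubs $y_1<y_2<y_3$. Now $W\setminus N[y_2]$ is connected and contains $y_1$ and $y_3$, but has no vertex of height $y_2$. This contradiction shows that $G$ is $t$-clean.
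\end{proof}

\section{Dealing with swarms}\label{sec:deal}

A $(d,r)$-swarm $(S,\mca L)$ is \emph{$t$-tight} if every path in $\mca L$ is seen by fewer than $r+t$ vertices of $S$, and every vertex of these paths has fewer than $t$ neighbors in $S$. Our goal in this section is:

\begin{theorem}\label{thm:deal}
For every $t\geq2$, the following holds for all sufficiently large $r$. Let $C\geq1$ satisfy $r\geq t^2\,4^{(9C)^t}$, and let $G$ be a graph on at most $r^C$ vertices with a $t$-tight $(r^{2t},r)$-swarm. Then $G$ contains a $t$-array or a subdivision of $W_{t\times t}$.
\end{theorem}

The bound on the number of vertices enters only through the next lemma.

\begin{lemma}\label{lem:word}
Let $t\in\N$ and $C\geq1$. Let $L$ be a path and let $S$ be a set of vertices outside $L$, all seeing $L$, such that each vertex of $L$ has at most $t$ neighbors in $S$. If $|L|\leq|S|^C$ and $|S|\geq t^2\,4^{(9C)^t}$, then some $t$ vertices of $S$ are aligned on a subpath of $L$.
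\end{lemma}
\begin{proof}
Draw $L$ from left to right. For a subpath $Q$, let $\sigma(Q)$ be the number of vertices of $S$ that see $Q$. Choose $Q_1$ maximizing $\sigma(Q)^{2C}/|Q|$, and let $a=\sigma(Q_1)$. Comparison with $L$ gives $a\geq\sqrt{|S|}$. By the choice of $Q_1$:

\sta{st:long}{Every subpath $Q$ of $L$ has $|Q|\geq(\sigma(Q)/a)^{2C}|Q_1|$.}

Let $\lambda_j=2^{(9C)^{j-1}}$. Then $\lambda_{j+1}\geq16\lambda_j(2\lambda_j)^{2C}$, and $a\geq t\lambda_{t+1}$. For $j=1,\ldots,t+1$, we construct a subpath $Q_j$ of $Q_1$, vertices $x_1,\ldots,x_{j-1}\in S$ and a set $A_j\subseteq S$. Writing $T_j$ for the part of $Q_1$ to the right of $Q_j$, we require that:
\begin{itemize}
\item $|A_j|\geq a/\lambda_j$, and every vertex of $A_j$ sees $Q_j$ but not $T_j$; and
\item $x_1,\ldots,x_{j-1}$ do not see $Q_j$, and $x_{j-1},\ldots,x_1$ are aligned on $T_j$ from left to right.
\end{itemize}
For $j=1$, let $A_1$ be the set of vertices of $S$ that see $Q_1$. The case $j=t+1$ proves the lemma.

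Suppose that step $j\leq t$ is done. Let $b=\lceil a/\lambda_{j+1}\rceil$, so $t\leq b\leq2a/\lambda_{j+1}$. Say that a subpath of $Q_j$ \emph{owns} $x\in A_j$ if it contains the rightmost neighbor of $x$ in $Q_j$. Starting from the left end of $Q_j$, greedily cut off $q=\lfloor|A_j|/(4b)\rfloor$ consecutive subpaths, called \emph{windows}, each owning between $b$ and $2b$ vertices. We have
$$q\geq\frac{\lambda_{j+1}}{8\lambda_j}-1>(2\lambda_j)^{2C}.$$
The set $A'$ of vertices of $A_j$ owned by no window has size at least $|A_j|/2\geq a/(2\lambda_j)$. Each vertex of $A'$ has a neighbor in $Q_j$ to the right of all windows.

If every vertex of $A'$ saw every window, then by \eqref{st:long} each window would have at least $(2\lambda_j)^{-2C}|Q_1|$ vertices. There are too many windows for that. So some $x_j\in A'$ does not see some window $Q_{j+1}$. Let $A_{j+1}$ be the set of vertices owned by $Q_{j+1}$. The neighbors of $x_j$ in $T_{j+1}$ lie in $Q_j$, while those of $x_1,\ldots,x_{j-1}$ lie in $T_j$. Hence both requirements hold for $j+1$.
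\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:deal}]
Let $(S,\mca L)$ be the swarm. By Lemma~\ref{lem:word}, for every $L\in\mca L$ we can fix a $t$-tuple of vertices of $S$ that is aligned on a subpath of $L$. If some tuple is chosen $t$ times, then $G$ contains a $t$-array. So we may assume that the tuples have at least $r^{2t}|S|/(t\cdot t!)>r^{2t-2}|S|$ distinct underlying sets.

Let $\Gamma$ be the graph on $S$ in which two vertices are adjacent if they lie in a common tuple. An $r^2$-degenerate graph on $S$ has at most $r^{2t-2}|S|$ cliques of size $t$. So $\Gamma$ has a subgraph of minimum degree more than $r^2$, say with vertex set $S'$. Assign to each edge of this subgraph a path of $\mca L$ whose tuple contains both ends. No path is assigned more than $t^2$ times, so there is a set $E$ of at least $r^2|S'|/(2t^2)$ edges that are assigned distinct paths.

Choose $S''\subseteq S'$ by including each vertex independently with probability $p=1/(2(r+t))$. Say that $xy\in E$ \emph{survives} if $x$ and $y$ are the only vertices of $S''$ that see its path. By tightness, this has probability at least $p^2/2$. Since $\mathbb E|S''|=p|S'|$ and $p\geq1/(4r)$, in some outcome the surviving edges form a non-empty graph $\Gamma''$ on $S''$ with at least $r|S''|/(16t^2)$ edges.

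For each surviving edge $xy$, take a minimal subpath of its path that is seen by both $x$ and $y$. Together with $S''$, these subpaths induce a subdivision of $\Gamma''$ in which every edge is subdivided. As $r$ is large, $\Gamma''$ has large treewidth, and by Theorem~\ref{thm:RS} it has a subdivision of $W_{t\times t}$ as a subgraph. The corresponding subgraph of $G$ is induced.
\end{proof}

\section{Obtaining a swarm}\label{sec:obtain}

The main step of the paper is the following.

\begin{theorem}\label{thm:obtain}
For every $t\in\N$ there is $\gamma>0$ such that the following holds for all sufficiently large $n$. Let $(\log n)^{-1/13}\leq\eps\leq1$, let $s=\lfloor n^{\gamma\eps^2}\rfloor$, and let $r\in\{1,\ldots,s\}$. Let $G$ be a $K_{t,t}$-free graph on at most $n$ vertices with $\ta(G)\geq n^{\eps}$. Then $G$ has the $s$-by-$s$ grid as an induced minor, or there is a $t$-tight $(s,r)$-swarm in $G$.
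\end{theorem}

We use two results from the literature.

\begin{theorem}[Korhonen \cite{Korhonen}]\label{thm:Korhonen}
There is a constant $c_3$ such that, for all $s,\Delta\in\N$, every graph of maximum degree at most $\Delta$ and treewidth at least $c_3(s^{10}+2^{\Delta^5})$ has the $s$-by-$s$ grid as an induced minor.
\end{theorem}

\begin{theorem}[Erd\H{o}s and Hajnal \cite{EH}]\label{thm:EH}
For every $t\in\N$ there is $\kappa>0$ such that every $K_{t,t}$-free graph on $N$ vertices has a clique or a stable set of size at least $N^\kappa$.
\end{theorem}

We also need two lemmas. A vertex that sees few paths may still have many neighbors in each of them, and the first lemma repairs this. Its aim is that of the sparsification in \cite{Korhonen}, but it works in one pass.

\begin{lemma}\label{lem:shortcut}
Let $P_1,\ldots,P_q$ be shortest paths in a graph with positive vertex lengths, and let $U$ be their union. Suppose that for every $u\in U$, the closed neighborhood $N[u]$ meets at most $C$ of the paths. Then there are connected sets $Q_1,\ldots,Q_q$ such that $Q_i$ contains the ends of $P_i$, no vertex is in more than $C$ of the $Q_i$, and $\bigcup_iQ_i$ induces a graph of maximum degree at most $5C$.
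\end{lemma}
\begin{proof}
Order $U$ by non-increasing length. Each $u\in U$ has at most three earlier neighbors in each $P_i$. Indeed, if it had four, then $u\notin P_i$, and a shortcut through $u$ would make $P_i$ shorter. So $u$ has at most $3C$ earlier neighbors.

We maintain each $Q_i$ as a sequence of distinct vertices, consecutive ones adjacent, with the same ends as $P_i$. Initially $Q_i=P_i$. Process the vertices $u$ of $U$ in order. If $u$ is in no $Q_i$, do nothing. Otherwise, for each $Q_i$ containing at least three neighbors of $u$ that are later in the order, replace by $u$ the part of $Q_i$ strictly between the two outermost such neighbors.

Throughout, the unprocessed vertices of $Q_i$ belong to $P_i$. Since $P_i$ is induced, $u$ was not in $Q_i$ before such a replacement. Moreover, every vertex of $Q_i$ lies in $P_i$ or sees $P_i$. Hence no vertex is ever in more than $C$ of the $Q_i$.

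The union of the $Q_i$ never gains a vertex. If $u$ is in the union just after being processed, then at most $C$ of the $Q_i$ contain later neighbors of $u$, and each contains at most two. So in the end, $u$ has at most $3C+2C$ neighbors in the union.
\end{proof}

The second lemma says that the density of a graph is controlled by its subgraphs of size comparable to its treewidth.

\begin{lemma}\label{lem:local}
Let $B,w\geq1$. Suppose that $J$ has a tree decomposition with bags of size at most $B$, and that all subgraphs of $J$ on at most $3B$ vertices have treewidth at most $w$. Then $J$ has at most $3w|V(J)|$ edges.
\end{lemma}
\begin{proof}
A graph of treewidth at most $w$ has at most $w$ times as many edges as vertices, so we may assume that $|V(J)|>3B$. Root the decomposition. For a node $x$, let $A_x$ be the set of vertices that appear in a bag below $x$ but not in the bag of $x$. Choose a lowest node $x$ with $|A_x|\geq B$. The children of $x$ split $A_x$ into pairwise anticomplete parts, each of size less than $2B$. Some union $A$ of these parts satisfies $B\leq|A|\leq2B$. All neighbors of $A$ outside $A$ lie in the bag of $x$, so at most $3Bw\leq3w|A|$ edges have an end in $A$. Delete $A$ and apply induction.
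\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obtain}]
Let $\kappa$ be as in Theorem~\ref{thm:EH}, and put
$$a=\min\Big\{\frac{\kappa}{2},\frac1{2t}\Big\},\qquad\gamma=\frac a{20000},\qquad\eta=\frac\eps8,\qquad m=2\big\lceil n^{a\eps^2/1000}\big\rceil,\qquad\Lambda=\log^3n.$$
Then $s^{20}\leq m$ and $\log m=\Omega_t((\log n)^{11/13})$. In particular, $m$ exceeds every fixed power of $\Lambda$, and $r+t\leq m$.

By Lemma~\ref{lem:cliques}, $G$ has an induced subgraph $G_1$ with clique number at most $\Lambda$ and treewidth at least $n^{\eps/4}$. Choose a non-empty induced subgraph $H$ of $G_1$ maximizing $(\tw(H)+1)/|H|^\eta$, and let $K=\tw(H)+1$. This choice gives:

\sta{st:minimal}{We have $K\geq n^{\eps/8}$, and $\tw(H[Y])+1\leq K(|Y|/|H|)^\eta$ for all non-empty $Y\subseteq V(H)$.}

Let $M=\lceil K^a\rceil$. Then $M^{\eta/2}\geq n^{a\eps^2/128}\geq m^7$, and so $K\geq M\geq m^{14}$.

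From now on we work in $H$. By Lemma~\ref{lem:flow} with $\nu(X)=|X|$, there is a geodesic flow in $H$ whose random path $P$ contains each vertex with probability at most $c_1\log^2n/K$. Call a vertex $v$ \emph{heavy} if $P$ meets $N[v]$ with probability more than $m^{-2}$.

\sta{st:heavy}{We may assume that more than $\sqrt K$ vertices are heavy.}

Otherwise $P$ contains a heavy vertex with probability at most $1/100$. Apply Lemma~\ref{lem:sample}, with $Z$ the set of heavy vertices and $\mca F$ the family of closed neighborhoods of the other vertices. Here $C=O(\log n/\log m)=O_t((\log n)^{2/13})$. The resulting paths satisfy the hypothesis of Lemma~\ref{lem:shortcut}. By that lemma and Lemma~\ref{lem:sample}(b), $H$ has an induced subgraph of maximum degree at most $5C$ and treewidth at least $m^{2/3}$. Since $(5C)^5=O_t((\log n)^{10/13})=o(\log m)$ and $s^{10}\leq\sqrt m$, Theorem~\ref{thm:Korhonen} gives the $s$-by-$s$ grid as an induced minor. This proves \eqref{st:heavy}.
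\medskip

Since $M>\Lambda$, Theorem~\ref{thm:EH} and \eqref{st:heavy} give a stable set $S$ of $M$ heavy vertices. Let $Z$ consist of $S$ and all vertices with at least $t$ neighbors in $S$. The common neighborhood of $t$ vertices of $S$ has no stable $t$-set, so by Ramsey's theorem it has at most $(\Lambda+1)^t$ vertices. Hence $|Z|\leq M+M^t(\Lambda+1)^t\leq K^{2/3}$, and $P$ meets $Z$ with probability at most $m^{-2}/2$. Consequently, for each $x\in S$, with probability at least $m^{-2}/2$ the path $P$ avoids $Z$ and is seen by $x$.

Sample $K$ independent copies of $P$, and discard those meeting $Z$. By Chernoff's bounds, there is an outcome in which every vertex is in at most $\Lambda$ of the remaining paths, and every $x\in S$ sees at least $K/(4m^2)$ of them. Here, and for the pieces below, we count with multiplicity.

Cut each remaining path greedily, from one end, into consecutive \emph{pieces}, each minimal subject to being seen by at least $r$ vertices of $S$. Discard a last part seen by fewer than $r$. As the paths avoid $Z$, every piece is seen by fewer than $r+t\leq m$ vertices of $S$. So there are at least $KM/(4m^3)-K$ pieces. Their sizes add up to at most $\Lambda|H|$, and therefore at most $\Lambda K\sqrt M$ of them have more than $|H|/(K\sqrt M)$ vertices. Call the other pieces \emph{short}. Since $\sqrt M\geq m^7$, there are at least $KM/(5m^3)$ short pieces.

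Let $J$ be the graph whose vertices are the short pieces, two being adjacent if they touch.

\sta{st:sparse}{$J$ has at most $3w|V(J)|$ edges, where $w=3\Lambda^2K/m^7$.}

Consider a set $A$ of short pieces, with union $Y$. In a tree decomposition of $H[Y]$, replace each bag by the set of pieces in $A$ that meet it. This gives a tree decomposition of $J[A]$, with bags larger by a factor of at most $\Lambda$. In particular, $J$ has a tree decomposition with bags of size at most $B=\Lambda K$. If $|A|\leq3B$, then $|Y|\leq3\Lambda|H|/\sqrt M$, and so \eqref{st:minimal} gives
$$\tw(J[A])\leq\Lambda K\Big(\frac{3\Lambda}{\sqrt M}\Big)^{\eta}\leq w.$$
Now Lemma~\ref{lem:local} applies. This proves \eqref{st:sparse}.
\medskip

By \eqref{st:sparse} and Tur\'an's theorem, $J$ has a stable set $\mca L$ with
$$|\mca L|\geq\frac{|V(J)|}{7w}\geq\frac{KM}{5m^3}\cdot\frac{m^7}{21\Lambda^2K}\geq sM.$$
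The members of $\mca L$ are pairwise anticomplete paths avoiding $Z$. Hence $(S,\mca L)$ is a $t$-tight $(s,r)$-swarm, as required.
\end{proof}

\section{The end}\label{sec:end}

Theorem~\ref{thm:poly} is the case $r=s$ of Theorem~\ref{thm:obtain}. For the other two theorems, we need one more known fact.

\begin{lemma}[Aboulker, Adler, Kim, Sintiari, Trotignon \cite{Aboulker}; see also \cite{Korhonen}]\label{lem:wall}
For every $t\in\N$ there is $s\in\N$ such that every graph with the $s$-by-$s$ grid as an induced minor contains a subdivision of $W_{t\times t}$ or the line graph of such a subdivision.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:alpha}]
We may assume that $t\geq2$ and that $G$ is $K_{t,t}$-free. Let $\eps=(\log n)^{-1/(13t)}$, so $\ta(G)\geq n^\eps$. Let $s$ be as in Theorem~\ref{thm:obtain}, and let $r=\lfloor s^{1/(2t)}\rfloor$. Then $\log r=\Omega_t(\eps^2\log n)=\Omega_t((\log n)^{12/13})$.

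If $G$ has the $s$-by-$s$ grid as an induced minor, then we are done by Lemma~\ref{lem:wall}. Otherwise, by Theorem~\ref{thm:obtain}, $G$ has a $t$-tight $(r^{2t},r)$-swarm. Let $C=\log n/\log r=O_t(\eps^{-2})$. Then $(9C)^t=O_t((\log n)^{2/13})=o(\log r)$, and so $r\geq t^2\,4^{(9C)^t}$. As $G$ has at most $n=r^C$ vertices, Theorem~\ref{thm:deal} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G$ be a $t$-clean graph on at most $n$ vertices that contains no $t$-array. By Theorem~\ref{thm:alpha}, $G$ has a tree decomposition in which every bag has independence number less than $k=2^{(\log n)^{1-1/(13t)}}$. Since $G$ is $K_t$-free, Ramsey's theorem shows that every bag has at most $(k+t)^t$ vertices. For large $n$, this is less than $2^{(\log n)^{1-1/(14t)}}$.
\end{proof}

\end{document}
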